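\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\II}{{\rm II}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Harmonic functions and Bakry-\'Emery curvature]{Heat kernel entropy and Yau's finite dimensionality conjecture for Bakry-\'Emery manifolds}
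\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g)$ be complete and let $X$ be a vector field with $\Ric+\frac12\mathcal{L}_Xg\geq0$. We show that the solutions of $\Delta u=Xu$ with polynomial growth of degree $d\geq 1$ form a space of dimension at most $(1+\sqrt{n/d})^{Cd}$, where $C$ is an absolute constant. This establishes the Bakry-\'Emery form of Yau's finite dimensionality conjecture with no further condition on $X$. It was known for $X=\nabla f$ with $f$ bounded. For all $n\geq5$ and $d\geq1$ our estimate is optimal up to the value of $C$, so the polynomial bound of Colding and Minicozzi has to be replaced by one that is exponential in $\sqrt d$.

Volume doubling fails in this generality. In its place we adapt two ideas from the work of Hein and Naber on the Ricci flow: the log-Sobolev inequality for heat kernel measures, and the Lipschitz dependence of a time-averaged entropy on its base point.
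\end{abstract}
\maketitle

\section{Introduction}

Our standing hypothesis is that $(M^n,g)$ is a complete connected Riemannian manifold carrying a smooth vector field $X$ such that
\begin{equation}\label{e:BE}
\Ric_X\equiv\Ric+\tfrac12\mathcal{L}_Xg\geq0.
\end{equation}
We put $L\equiv\Delta-X$. If $X=\nabla f$, then $L$ is the weighted Laplacian $\Delta_f$ and $\Ric_X$ is the Bakry-\'Emery tensor $\Ric_f=\Ric+\nabla^2f$. Let $p_t(x,y)$ be the minimal heat kernel of $L$ with respect to the \emph{Riemannian} volume, and write
\[
d\nu_{x,t}\equiv p_t(x,\cdot)\,d\vol,\qquad P_t\phi(x)\equiv\int\phi\,d\nu_{x,t}.
\]

\begin{definition}
Fix $o\in M$ and a real number $d\geq1$. Let $\cP_d(M)$ be the space of smooth solutions of $\partial_tu=Lu$ on $M\times(-\infty,0]$ such that
\[
|u(x,t)|\leq C_u(1+\dist(o,x)+|t|)^d
\]
for some constant $C_u$. Let $\cH_d(M)\subseteq\cP_d(M)$ consist of the solutions that do not depend on $t$.
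\end{definition}

\subsection{Harmonic functions of polynomial growth}

For $X=0$, Yau \cite{Y} conjectured that $\cH_d(M)$ has finite dimension. Colding and Minicozzi proved this in \cite{CM1}, and the optimal order $\dim\cH_d\leq C(n)d^{n-1}$ was found in \cite{CM2,Li}. Ancient solutions are treated in \cite{LZ,CM3}. These proofs use volume doubling together with a Poincar\'e or mean value inequality on balls. They extend to weighted spaces on which those tools survive, as they do under a curvature-dimension condition with finite dimension parameter \cite{HKX}. Under $\Ric_f\geq0$, Munteanu and Wang \cite{MW} proved that $\dim\cH_d<\infty$ when $f$ is bounded, in which case doubling follows from Wei and Wylie \cite{WW}.

If $f$ is unbounded, doubling already fails for a linear function on $\R^n$. Bounded $f$-harmonic functions are still constant \cite{Br}. To our knowledge, however, the finite dimensionality of $\cH_d$ for all $d$ has remained open, even when $|\nabla f|$ is bounded. We prove it for arbitrary $X$.

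\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that \eqref{e:BE} implies
\[
\dim\cH_d(M)\leq\dim\cP_d(M)\leq\big(1+\sqrt{n/d}\,\big)^{Cd}\leq e^{C\sqrt{nd}}
\]
for all $d\geq1$. One may take $C=1200$.
\end{theorem}

The theorem applies in particular to every complete steady Ricci soliton, with no curvature or noncollapsing assumption. For fixed $d$ the bound is polynomial in $n$, as it is on $\R^n$. For fixed $n$ it is not polynomial in $d$, and this cannot be avoided.

\begin{theorem}\label{t:sharp}
There is an absolute constant $c>0$ with the following property. For all $n\geq5$ and $d\geq1$ there exist a complete manifold $(M^n,g)$ of bounded curvature and a function $f$ with bounded gradient such that $\Ric_f\geq0$ and
\[
\dim\cH_d(M)\geq\big(1+\sqrt{n/d}\,\big)^{cd}.
\]
\end{theorem}

\begin{remark}
The examples depend on $d$. They rule out any bound by a polynomial in $d$ that depends only on $n$. We do not determine the optimal growth in $d$ for $2\leq n\leq4$, or for steady solitons.
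\end{remark}

The construction turns eigenfunctions into harmonic functions, so it also yields a spectral estimate.

\begin{corollary}\label{c:spectrum}
Let $\Sigma^n$ be closed and connected with $\Ric_\varphi\geq g$. For $\lambda\geq1$, the operator $-\Delta_\varphi$ has at most $(1+\sqrt{n/\lambda})^{2C\lambda}$ eigenvalues in $[0,\lambda]$, counted with multiplicity.
\end{corollary}

E.~Milman \cite{Mi} raised the problem of comparing such spectra with that of Gaussian space. For $\lambda\leq n$ the corollary matches the Gaussian count up to the constant in the exponent. Proposition \ref{p:closed} shows that this is no longer possible when $\lambda\gg n$.

Here is the plan of the proof of Theorem \ref{t:main}. Take harmonic functions $u^1,\dots,u^N$ that are orthonormal for $\nu_{o,t}$. Choose a random point with law $\frac1N\sum(u^i)^2\,\nu_{o,t}$ and let it diffuse for a time $s$. Since the vector $(u^1,\dots,u^N)$ evolves as a martingale, the final position remembers its initial direction in $\R^N$. The two positions therefore share about $\log N$ units of information. The main work is to bound this information from above.

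For this we follow Hein and Naber \cite{HN}. They showed that the conjugate heat kernel measures of a Ricci flow satisfy universal Poincar\'e and log-Sobolev inequalities. They used these to prove that the pointed Nash entropy, a time average of Perelman's entropy, is Lipschitz in its base point. The next two subsections describe the forms these ideas take here.

\subsection{Lipschitz continuity of the entropy}

The Lipschitz estimate of \cite{HN} and its sharpening by Bamler \cite{Ba} rely on Perelman's monotonicity formulas, which we do not have under \eqref{e:BE}. Averaging in time is nevertheless enough. If the entropies $\cN_x(s)\equiv-\int\log p_s(x,\cdot)\,d\nu_{x,s}$ are finite, then Proposition \ref{p:transport} gives
\begin{equation}\label{e:nash}
\int_0^\infty|\cN_x(s)-\cN_z(s)|^2\,ds\leq\frac n2\,\dist(x,z)^2,
\end{equation}
and a similar estimate holds for mixtures of heat kernels. It matters that the entropy is taken relative to $d\vol$: the version relative to $e^{-f}d\vol$ fails for linear $f$ on $\R$. We use these estimates through the following quantity, which is the entropy of a mixture minus the average entropy of its components.

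\begin{definition}
For a probability measure $\sigma$ on $M$ and $s>0$, let $\cI_s(\sigma)$ be the mutual information $I(Y;Z)$, where $Y$ has law $\sigma$ and $Z$ has conditional law $\nu_{Y,s}$.
\end{definition}

\begin{theorem}\label{t:info}
For every probability measure $\sigma$, every $z\in M$ and every $s>0$,
\[
\cI_s(\sigma)^2\leq\frac{2n}{s}\int\dist(z,y)^2\,d\sigma(y).
\]
\end{theorem}

\begin{remark}
Inequality \eqref{e:nash} belongs to the family of dimensional Wasserstein contraction estimates of Bolley, Gentil and Guillin. These were proved under finite dimensional curvature conditions \cite{BGG,Ge} and for Fokker-Planck equations on $\R^n$ \cite{BGG2}. Our proof uses the Eulerian method of \cite{OW,BGG,Ge}, arranged so that no control at infinity is needed.
\end{remark}

Theorem \ref{t:info} also restricts the topology. For $X=\nabla f$ with $f$ bounded, the stronger conclusion of polynomial growth is proved in \cite{WW}.

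\begin{corollary}\label{c:pi1}
Under \eqref{e:BE}, every finitely generated subgroup of $\pi_1(M)$ has subexponential growth.
\end{corollary}

\subsection{Log-Sobolev inequalities at all scales}

A single application of Theorem \ref{t:info} loses too much when $s\ll t$. But $\nu_{o,t}$ is a mixture of heat kernel measures of any smaller scale, and each of these has its own log-Sobolev inequality. This lets us locate a random point one dyadic scale at a time, at a cost that decays geometrically.

\begin{theorem}\label{t:chain}
Let $t,\kappa>0$, and let $\phi$ be a locally Lipschitz function with
\[
\int\phi^2\,d\nu_{o,t}=1,\qquad 4t\int|\nabla\phi|^2\,d\nu_{o,t}\leq\kappa.
\]
Then for $s=nt/\kappa$ we have $\cI_s(\phi^2\nu_{o,t})\leq40\min\{\kappa,\sqrt{n\kappa}\}$.
\end{theorem}

We apply this with $\kappa=20d$, which accounts for the exponent $\sqrt{nd}$ in Theorem \ref{t:main}.

\section{Background material}

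\subsection{Entropy and information}

We write $\KL(\sigma|\nu)$ for relative entropy and put $\Ent_\nu(F)\equiv\int F\log F\,d\nu-(\int F\,d\nu)\log\int F\,d\nu$. Recall that
\begin{equation}\label{e:DV}
\KL(\sigma|\nu)\geq\int\psi\,d\sigma-\log\int e^\psi\,d\nu,
\end{equation}
and that the supremum over bounded continuous $\psi$ gives equality. The mutual information $I(Y;Z)$ is the relative entropy of the joint law with respect to the product of the marginals. We use the following standard facts \cite{PW}. Mutual information is lower semicontinuous under weak convergence of joint laws. It satisfies the chain rule and the data processing inequality. Finally, $I(Y;Z)\leq\E\,\KL({\rm law}(Z|Y)\,|\,\mu)$ for every probability measure $\mu$. By data processing, $\cI_s(\sigma)$ is nonincreasing in $s$.

\subsection{Inequalities for heat kernel measures}

The first two statements below go back to the method of Bakry and \'Emery \cite{BE}, and (2) is the static counterpart of the log-Sobolev inequality in \cite{HN}. The third is Wang's log-Harnack inequality, rewritten using \eqref{e:DV}. Proofs for general $X$ are in \cite[Chapter 2]{Wa}.

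\begin{theorem}\label{t:known}
Under \eqref{e:BE}, the following hold for all $x,z\in M$ and $t>0$.
\begin{enumerate}
\item $P_t1=1$, and $|\nabla P_t\phi|\leq P_t|\nabla\phi|$ for $\phi\in C^1_b(M)$.
\item $\Ent_{\nu_{x,t}}(\phi^2)\leq4t\int|\nabla\phi|^2\,d\nu_{x,t}$ for $\phi\in C^1_b(M)$.
\item $\KL(\nu_{x,t}|\nu_{z,t})\leq\dist(x,z)^2/(4t)$.
\end{enumerate}
\end{theorem}

Since $M$ is complete, (2) extends by approximation to all locally Lipschitz $\phi\in L^2(\nu_{x,t})$. We also need a case of reverse hypercontractivity, compare \cite{Bo,BBG}. It follows from (2) by interpolating along the heat flow.

\begin{lemma}\label{l:reverse}
If $w$ is smooth and $P_{2s}(w^2)(y)<\infty$, then
\[
\int\log P_s(w^2)\,d\nu_{y,s}\geq2\log P_{2s}|w|(y).
\]
\end{lemma}

\begin{proof}
Let $\psi>0$ be smooth and constant outside a compact set. For $a\in(s,2s]$ put
\[
q\equiv1-\frac sa,\qquad\psi_a\equiv P_{2s-a}\psi,\qquad\Lambda(a)\equiv\frac1q\log\int\psi_a^q\,d\nu_{y,a}.
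\]
The functions $\psi_a$ lie between positive constants and have bounded gradients, so It\^o's formula gives
\[
\Lambda'(a)\int\psi_a^q\,d\nu_{y,a}=\frac{q'}{q^2}\Ent_{\nu_{y,a}}(\psi_a^q)+(q-1)\int\psi_a^{q-2}|\nabla\psi_a|^2\,d\nu_{y,a}.
\]
This is nonpositive by Theorem \ref{t:known}(2), because $aq'=1-q$. Comparing $a\downarrow s$ with $a=2s$ yields $\int\log P_s\psi\,d\nu_{y,s}\geq2\log P_{2s}\sqrt\psi(y)$. Now take $\psi=\delta+\chi w^2$ with a cutoff function $\chi$. Let $\chi\uparrow1$ and then $\delta\downarrow0$, using monotone convergence.
\end{proof}

\subsection{Moment estimates}

By the maximum principle on an exhaustion, a nonnegative supersolution of the heat equation, in the barrier sense, dominates the minimal solution with the same initial values. We use this in both of the next two proofs. The first begins with Bamler's variance estimate \cite{Ba}, whose argument tolerates a drift.

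\begin{lemma}\label{l:moment}
Let $\nu=\nu_{x,t}$. For every probability measure $\sigma$,
\[
\iint\dist(y,z)^2\,d\sigma(y)\,d\nu(z)\leq16t\,(n+\KL(\sigma|\nu)).
\]
\end{lemma}

\begin{proof}
Let $\gamma:[0,\ell]\to M$ be a unit speed minimal geodesic from $y$ to $z\neq y$, with parallel orthonormal normal fields $e_i$. Vary the endpoint $y$ using $\cos(\pi r/2\ell)e_i$ and the endpoint $z$ using $\sin(\pi r/2\ell)e_i$. The second variation formula gives, in the barrier sense,
\[
(L_y+L_z)\dist\leq\frac{(n-1)\pi^2}{4\ell}-\int_0^\ell\Ric(\gamma',\gamma')\,dr-\langle X,\gamma'\rangle\Big|_0^\ell\leq\frac{(n-1)\pi^2}{4\ell}.
\]
Thus $(L_y+L_z)\dist^2\leq\frac12(n-1)\pi^2+4\leq5n$, and on the diagonal the left side equals $4n$. So $\dist^2+5nt$ is a supersolution on $M\times M$, and $\iint\dist^2\,d\nu\,d\nu\leq5nt$.

The function $G(y)\equiv(\int\dist(y,z)^2\,d\nu(z))^{1/2}$ is $1$-Lipschitz, and its $\nu$-mean $\bar G$ is at most $\sqrt{5nt}$. Theorem \ref{t:known}(2) and the Herbst argument \cite{Le} give $\int e^{\lambda(G-\bar G)}d\nu\leq e^{t\lambda^2}$ for all $\lambda\in\R$. Averaging over a centered Gaussian $\lambda$ of variance $1/(4t)$, we find $\int e^{(G-\bar G)^2/8t}\,d\nu\leq\sqrt2$. By \eqref{e:DV},
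\[
\int G^2\,d\sigma\leq2\bar G^2+2\int(G-\bar G)^2\,d\sigma\leq10nt+16t\big(\KL(\sigma|\nu)+\log\sqrt2\big),
\]
which implies the claim.
\end{proof}

For $u\in\cP_d(M)$ and $t\geq0$ we write
\[
u_t\equiv u(\cdot,-t),\qquad Q_t(u)\equiv\int u_t^2\,d\nu_{o,t}.
\]

\begin{lemma}\label{l:Q}
Every $u\in\cP_d(M)$ satisfies $u_t=P_su_{t+s}$ and $u_t\in L^2(\nu_{x,s})$ for all $x,s,t$. Moreover,
\[
Q_t(u)=u(o,0)^2+2\int_0^t\!\int|\nabla u_a|^2\,d\nu_{o,a}\,da\leq C'_u(1+t)^{2d}.
\]
\end{lemma}

\begin{proof}
Let $r=\dist(o,\cdot)$. By the Riccati equation, $Lr$ is nonincreasing along minimal geodesics from $o$. Hence $U\equiv(1+r^2)^{1/2}$ satisfies $LU\leq C_0$ in the barrier sense, for some $C_0=C_0(M,X,o)\geq0$. For each $k\geq2$, the function $(U+(C_0+k)t)^k$ is then a supersolution. So if $B$ is the $L$-diffusion from $x$ and $\tau$ is its exit time from a smooth bounded domain, then
\[
\E\,U(B_{s\wedge\tau})^k\leq(U(x)+(C_0+k)s)^k.
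\]
It follows that the local martingale $a\mapsto u_{t+a}(B_a)$ is a square integrable martingale on bounded time intervals. Its mean and its quadratic variation give the two identities. The case $k=2d$ gives the integrability and growth statements.
\end{proof}

\section{Lipschitz continuity of the entropy}

In this section we prove Theorem \ref{t:info}. As its base point moves, a heat kernel measure is carried along by a vector field. The Bochner formula bounds the derivative of this field in $L^2$ over spacetime, and hence bounds the rate at which the field changes volume.

\subsection{Transporting heat kernel measures}

On $1$-forms we define
\[
\vec L\alpha\equiv\Delta\alpha-\nabla_X\alpha-\alpha\circ(\Ric+\nabla X),
\]
where $\Delta$ is the rough Laplacian. Then $dL=\vec Ld$. The formal adjoints with respect to $d\vol$, acting on functions and vector fields, are
\[
L^*\rho=\Delta\rho+\Div(\rho X),\qquad\vec L^*m=\Delta m+\nabla_Xm+(\Div X)m-\Ric(m)-\nabla_mX.
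\]

\begin{lemma}\label{l:forms}
There is a kernel $K_s(x,y):T_y^*M\to T_x^*M$, smooth in $(s,x,y)$ for $s>0$, with operator norm at most $p_s(x,y)$. It solves $\partial_sK=\vec L^*K$ in the variable $y$, and
\[
dP_s\phi(x)=\int K_s(x,y)\,d\phi(y)\,d\vol(y)\quad\text{for all }\phi\in C_0^\infty(M).
\]
\end{lemma}

\begin{proof}
If $\partial_s\alpha=\vec L\alpha$, then $(\partial_s-L)|\alpha|^2=-2|\nabla\alpha|^2-2\Ric_X(\alpha,\alpha)$. By Kato's inequality $|\alpha|$ is a subsolution. The Dirichlet heat kernels of $\vec L$ on an exhaustion of $M$ are therefore bounded by $p_s$. They solve parabolic systems in both variables, so a subsequence converges smoothly on compact sets. Let $K$ be the limit.

By interior estimates up to the initial time, $\int K_s\,d\phi\,d\vol$ is a bounded solution with initial value $d\phi$. By Theorem \ref{t:known}(1), so is $dP_s\phi$. The norm of their difference is a bounded subsolution with zero initial value, and it vanishes because $P_s1=1$.
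\end{proof}

\begin{proposition}\label{p:transport}
Let $\sigma=\sum_i\sigma_i\delta_{x_i}$ be a finitely supported probability measure and let $z\in M$. Put $\bar p_s\equiv\sum\sigma_ip_s(x_i,\cdot)$ and $W^2\equiv\sum\sigma_i\dist(z,x_i)^2$. Then there is a smooth family of diffeomorphisms $\Psi_s$, $s>0$, pushing $\nu_{z,s}$ forward to $\bar p_s\,d\vol$, such that
\[
\int_0^\infty\!\!\int\big|\log\bar p_s(\Psi_s(y))-\log p_s(z,y)\big|^2\,d\nu_{z,s}(y)\,ds\leq\frac n2W^2.
\]
\end{proposition}

\begin{proof}
(1) Let $c_i:[0,1]\to M$ be a minimal geodesic from $z$ to $x_i$, with speed $\ell_i$. For $\lambda\in[0,1]$ and $s>0$ we define two functions and a vector field in the variable $y$ by
\begin{gather*}
\rho\equiv\sum\sigma_i\,p_s(c_i(\lambda),y),\qquad q\equiv\sum\sigma_i\ell_i^2\,p_s(c_i(\lambda),y),\\
m\equiv\sum\sigma_i\,K_s(c_i(\lambda),y)^Tc_i'(\lambda).
\end{gather*}
Both $\rho$ and $q$ are annihilated by $\partial_s-L^*$, and $\int q\,d\vol=W^2$. Lemma \ref{l:forms} gives
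\begin{equation}\label{e:cont}
\partial_sm=\vec L^*m,\qquad\partial_\lambda\rho+\Div m=0.
\end{equation}
The smooth vector field $v\equiv m/\rho$ satisfies $|v|\leq\max\ell_i$. By Cauchy-Schwarz it also satisfies $\rho|v|^2\leq q$.

(2) The first equation in \eqref{e:cont} can be written as
\[
\partial_sv=\Delta v+\nabla_{X+2\nabla\log\rho}\,v-\Ric(v)-\nabla_vX.
\]
Consequently,
\[
(\partial_s-L^*)(q-\rho|v|^2)=2\rho|\nabla v|^2+2\rho\,\Ric_X(v,v)\geq2\rho|\nabla v|^2.
\]
Since $q-\rho|v|^2\geq0$, comparison on an exhaustion shows that for $0<\epsilon<T$,
\[
q(T,y)\geq2\int_\epsilon^T\!\!\int(\rho|\nabla v|^2)(s,y')\,p_{T-s}(y',y)\,d\vol(y')\,ds.
\]
Integrate in $y$, use $P_{T-s}1=1$, and let $\epsilon\to0$ and $T\to\infty$. For each $\lambda$ we obtain
\begin{equation}\label{e:dissipation}
\int_0^\infty\!\!\int|\nabla v|^2\rho\,d\vol\,ds\leq\tfrac12W^2.
\end{equation}

(3) Fix $s$. As $v$ is bounded and $M$ is complete, $v$ generates a flow of diffeomorphisms $\Psi_{\lambda,s}$, $\lambda\in[0,1]$. Along the flow, the logarithm of the Jacobian has derivative $\Div v$, while by \eqref{e:cont} the derivative of $\log\rho$ is $-\Div v$. Hence $\Psi_{\lambda,s}$ pushes $\nu_{z,s}$ forward to $\rho\,d\vol$, and $\Psi_s\equiv\Psi_{1,s}$ satisfies
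\[
\big|\log\bar p_s(\Psi_s(y))-\log p_s(z,y)\big|^2\leq n\int_0^1|\nabla v|^2(\Psi_{\lambda,s}(y))\,d\lambda.
\]
Integrating against $d\nu_{z,s}\,ds$ and applying \eqref{e:dissipation} completes the proof.
\end{proof}

\subsection{The information bound}

\begin{proof}[Proof of Theorem \ref{t:info}]
We may assume that $\sigma$ has finite second moment. The map $x\mapsto\nu_{x,s}$ is weakly continuous, so by lower semicontinuity we may also assume that $\sigma$ is finitely supported.

Let $\Psi_s$ and $\Psi_s^i$ be the maps that Proposition \ref{p:transport} gives for $\sigma$ and for $\delta_{x_i}$. Fix $s$. Let $Z_0$ have law $\nu_{z,s}$, choose the index $i$ independently with probabilities $\sigma_i$, and put
\[
Z\equiv\Psi_s^i(Z_0),\qquad\bar Z\equiv\Psi_s(Z_0).
\]
Given $i$, the law of $Z$ is $\nu_{x_i,s}$. Thus $\cI_s(\sigma)$ is the mean of the integrable random variable $\log p_s(x_i,Z)-\log\bar p_s(Z)=A_s-B_s+D_s$, where
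\begin{gather*}
A_s\equiv\log p_s(x_i,Z)-\log p_s(z,Z_0),\qquad B_s\equiv\log\bar p_s(\bar Z)-\log p_s(z,Z_0),\\
D_s\equiv\log\bar p_s(\bar Z)-\log\bar p_s(Z).
\end{gather*}
By Proposition \ref{p:transport}, each of $\int_0^\infty\E A_s^2\,ds$ and $\int_0^\infty\E B_s^2\,ds$ is at most $\frac n2W^2$. In particular $D_s$ is integrable for almost every $s$. It is the difference of two random variables with the same law. Truncating both to $[-k,k]$ and using dominated convergence, we see that $\E D_s=0$. Therefore
\[
\int_0^\infty\cI_s(\sigma)^2\,ds\leq2\int_0^\infty(\E A_s^2+\E B_s^2)\,ds\leq2nW^2.
\]
The theorem follows because $\cI_s(\sigma)$ is nonincreasing in $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pi1}]
We work on the universal cover, which also satisfies \eqref{e:BE}. Let $S$ be a finite symmetric set of deck transformations containing the identity, each moving $z$ by at most $\delta$. Let $\sigma$ be uniform on $S^kz$. Fix $s$ and a compact set $\Omega$ with $\nu_{z,s}(\Omega)\geq\frac12$. There is a $b<\infty$ such that every point lies in at most $b$ translates of $\Omega$. Apply \eqref{e:DV} to the function $(\gamma z,y)\mapsto\log(1+|S^k|1_{\gamma\Omega}(y))$, and then Theorem \ref{t:info}:
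\[
\tfrac12\log|S^k|-\log(1+b)\leq\cI_s(\sigma)\leq k\delta\sqrt{2n/s}.
\]
Divide by $k$, let $k\to\infty$, and then let $s\to\infty$.
\end{proof}

\section{Log-Sobolev inequalities and chaining}

We now combine Theorem \ref{t:info} with the log-Sobolev inequality to prove Theorem \ref{t:chain}. The argument is a chaining of mutual information, a device that appears in another setting in \cite{AAV}.

\begin{proof}[Proof of Theorem \ref{t:chain}]
Put $F\equiv\phi^2$ and $\sigma\equiv F\nu_{o,t}$.

(1) Suppose that $\kappa\leq n$. The log-Sobolev inequality gives $\KL(\sigma|\nu_{o,t})\leq\kappa$. By Lemma \ref{l:moment} there is a point $z$ with $\int\dist(z,\cdot)^2d\sigma\leq32nt$. Then Theorem \ref{t:known}(3) yields
\[
\cI_s(\sigma)\leq\int\KL(\nu_{y,s}|\nu_{z,s})\,d\sigma(y)\leq\frac{32nt}{4s}=8\kappa.
\]

(2) From now on $\kappa>n$, so that $s<t$. Let $J\geq0$ be the largest integer with $2^{-J}t\geq s$. Define
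\[
\tau_j\equiv2^{-j}t,\qquad h_j\equiv\tau_j-\tau_{j+1}\qquad(0\leq j\leq J),
\]
with the conventions $\tau_{J+1}\equiv0$ and $h_{J+1}\equiv s$. For $0\leq j\leq J$ we then have
\begin{equation}\label{e:scales}
h_j\leq2h_{j+1},\qquad n\leq2^{-j}\kappa.
\end{equation}
Consider the Markov chain $\mathbf Y=(Y_0,\dots,Y_{J+1})$ with $Y_0=o$, in which $Y_{j+1}$ has conditional law $\nu_{Y_j,h_j}$. We multiply its law by the density $F(Y_{J+1})$ and work with the new law. Then $Y_{J+1}$ has law $\sigma$, and $Y_j$ has law $(P_{\tau_j}F)\,\nu_{o,t-\tau_j}$.

Conditionally on $Y_j=y$, the rest of the chain has density $F(Y_{J+1})/P_{\tau_j}F(y)$ with respect to its original law. Data processing and the log-Sobolev inequality for $\nu_{y,\tau_j}$ give
\[
\KL\big({\rm law}(Y_{j+1}|Y_j=y)\,\big|\,\nu_{y,h_j}\big)\leq\frac{\Ent_{\nu_{y,\tau_j}}(F)}{P_{\tau_j}F(y)}\leq\frac{4\tau_jP_{\tau_j}|\nabla\phi|^2(y)}{P_{\tau_j}F(y)}.
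\]
The mean of the right side under the law of $Y_j$ is $4\tau_j\int|\nabla\phi|^2d\nu_{o,t}\leq2^{-j}\kappa$.

(3) Given $\mathbf Y$, choose independent points $Z_0,\dots,Z_{J+1}$, where $Z_j$ has law $\nu_{Y_j,h_j}$. Conditionally on $Y_j$, the points $Y_{j+1}$ and $Z_j$ are independent. So Lemma \ref{l:moment}, step (2) and \eqref{e:scales} show that
\begin{equation}\label{e:close}
\E\,\dist(Y_{j+1},Z_j)^2\leq16h_j(n+2^{-j}\kappa)\leq64h_{j+1}2^{-j}\kappa\qquad(0\leq j\leq J).
\end{equation}
Since $Z_0$ is independent of $\mathbf Y$, data processing and the chain rule give
\[
\cI_s(\sigma)=I(Y_{J+1};Z_{J+1})\leq I(\mathbf Y;Z_0,\dots,Z_{J+1})=\sum_{j=0}^JI(\mathbf Y;Z_{j+1}\,|\,Z_0,\dots,Z_j).
\]
Given $\mathbf Y$ and $Z_0,\dots,Z_j$, the law of $Z_{j+1}$ is $\nu_{Y_{j+1},h_{j+1}}$. Hence the $j$th term equals $\E\,\cI_{h_{j+1}}(\mu_j)$, where $\mu_j$ is the conditional law of $Y_{j+1}$ given $Z_0,\dots,Z_j$. We apply Theorem \ref{t:info} to $\mu_j$ with $z=Z_j$. By Jensen's inequality and \eqref{e:close},
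\[
\cI_s(\sigma)\leq\sum_{j=0}^J\Big(\frac{2n}{h_{j+1}}\E\,\dist(Y_{j+1},Z_j)^2\Big)^{1/2}\leq\sqrt{128n\kappa}\,\sum_{j=0}^\infty2^{-j/2}\leq40\sqrt{n\kappa}.\qedhere
\]
\end{proof}

\section{Proof of the dimension bound}

We first show that a large space of solutions forces the information to be large. Theorem \ref{t:main} then follows by comparing this with Theorem \ref{t:chain} at a suitable time.

\begin{proposition}\label{p:lower}
Let $u^1,\dots,u^N\in\cP_d(M)$ be orthonormal for $Q_t$, and put $\sigma\equiv\frac1N\sum(u^i_t)^2\,\nu_{o,t}$. Then for all $s>0$,
\[
\log N\leq\cI_s(\sigma)+\log\Big(\frac1N\sum_{i=1}^NQ_{t+2s}(u^i)\Big).
\]
\end{proposition}

\begin{proof}
Write $\Phi\equiv(u^1,\dots,u^N)$. The unit vector $e\equiv\Phi_t/|\Phi_t|$ is defined $\sigma$-almost everywhere, and orthonormality says that $\int e\otimes e\,d\sigma=\frac1N{\rm Id}$. Define
\[
S(z)\equiv P_s(\Phi_{t+2s}\otimes\Phi_{t+2s})(z),\qquad G(y,z)\equiv\frac{\langle S(z)e(y),e(y)\rangle}{\tr S(z)}.
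\]
The components of $\Phi_{t+2s}$ are linearly independent because $Q_{t+2s}\geq Q_t$, so the matrix $S(z)$ is positive definite. Moreover, $\int G(y,z)\,d\sigma(y)=1/N$ for every $z$. If $(Y,Z)$ is the pair defining $\cI_s(\sigma)$, then \eqref{e:DV} gives
\begin{equation}\label{e:test}
\cI_s(\sigma)\geq\log N+\E\log G(Y,Z).
\end{equation}
We split $\log G(Y,Z)=\xi_1-\xi_2$, where
\[
\xi_1\equiv\log\frac{\langle S(Z)e(Y),e(Y)\rangle}{|\Phi_t(Y)|^2}\leq\xi_2\equiv\log\frac{\tr S(Z)}{|\Phi_t(Y)|^2}.
\]
By the definition of $\sigma$ and the semigroup property,
\begin{equation}\label{e:xi2}
\E\,e^{\xi_2}\leq\frac1N\int P_{2s}|\Phi_{t+2s}|^2\,d\nu_{o,t}=\frac1N\sum Q_{t+2s}(u^i).
\end{equation}
Next fix $y$ and put $w\equiv\langle e(y),\Phi_{t+2s}\rangle$. Then $\langle Se(y),e(y)\rangle=P_s(w^2)$, and $P_{2s}w(y)=|\Phi_t(y)|$ by Lemma \ref{l:Q}. So Lemma \ref{l:reverse} says that $\E(\xi_1|Y=y)\geq0$. Together with \eqref{e:xi2}, this shows that $\xi_1$ and $\xi_2$ are integrable and that $\E(\xi_1-\xi_2)\geq-\log\E\,e^{\xi_2}$. Substituting into \eqref{e:test} proves the claim.
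\end{proof}

To select the time we use the determinant argument of \cite{CM1,Li}. Gaussian $L^2$ norms were used in a similar way for ancient mean curvature flows in \cite{CM4}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $V\subseteq\cP_d(M)$ have finite dimension $N\geq1$. By Lemma \ref{l:Q}, the quadratic forms $Q_t$ on $V$ are nondecreasing and locally absolutely continuous in $t$. Their null spaces have trivial intersection, so $Q_t$ is positive definite for all $t\geq t_0$, for some $t_0\geq1$. In a fixed basis of $V$,
\[
D(t)\equiv\log\det Q_t\leq2dN\log t+O(1).
\]
Put $\kappa\equiv20d$ and $\theta\equiv1+2n/\kappa$. The functions $tD'(t)$ and $(D(\theta t)-D(t))/\log\theta$ are nonnegative. The integral of each over $[t_0,T]$ with respect to $dt/t$ is at most $2dN\log T+O(1)$. We can therefore find a time $t$ at which $Q_t'(u)=2\int|\nabla u_t|^2d\nu_{o,t}$ for all $u\in V$ and
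\[
tD'(t)\leq5dN,\qquad D(\theta t)-D(t)\leq5dN\log\theta.
\]
Choose a $Q_t$-orthonormal basis $u^1,\dots,u^N$ that diagonalizes $Q_{\theta t}$. The two inequalities become
\[
2t\sum_i\int|\nabla u^i_t|^2\,d\nu_{o,t}\leq5dN,\qquad\sum_i\log Q_{\theta t}(u^i)\leq5dN\log\theta.
\]
All terms in these sums are nonnegative. After reordering, there is thus an $N'\geq N/2$ such that $Q_{\theta t}(u^i)\leq\theta^{10d}$ for $i\leq N'$. The function $\phi\equiv(\frac1{N'}\sum_{i\leq N'}(u^i_t)^2)^{1/2}$ has unit norm in $L^2(\nu_{o,t})$, and
\[
4t\int|\nabla\phi|^2\,d\nu_{o,t}\leq\frac{10dN}{N'}\leq\kappa.
\]
Let $s\equiv nt/\kappa$, so that $t+2s=\theta t$. Proposition \ref{p:lower} and Theorem \ref{t:chain} give
\[
\log N\leq\log2+40\min\{\kappa,\sqrt{n\kappa}\}+10d\log\theta.
\]
Put $\omega\equiv d\log(1+\sqrt{n/d})$. Then $\omega\geq(\log2)\min\{d,\sqrt{nd}\}\geq\log2$ and $d\log\theta\leq2\omega$. We conclude that $\log N\leq(21+800/\log2)\,\omega\leq1200\,\omega$.
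\end{proof}

\section{Sharpness of the dimension bound}

The examples are built in two steps. We first pass from eigenfunctions on a closed manifold to harmonic functions on a warped product. We then construct closed manifolds with many small eigenvalues.

\subsection{From eigenfunctions to harmonic functions}

\begin{proposition}\label{p:warp}
Let $(\Sigma^{n-1},h)$ be closed and connected with $\Ric_\varphi\geq h$. Then $M=\R\times\Sigma$ carries a complete metric of bounded curvature and a function $f$ with bounded gradient such that $\Ric_f\geq0$ and, for all $d\geq1$, the dimension of $\cH_d(M)$ is at least the number of eigenvalues of $-\Delta_\varphi$ in $[0,d/2]$.
\end{proposition}

\begin{proof}
Put $\beta\equiv\max|\nabla\varphi|$, $B\equiv n-1+2\beta^2$ and $R\equiv B+4$. Choose a smooth function $A$ on $\R$ with $A=R$ on $(-\infty,0]$, $A(r)=r$ on $[2R,\infty)$, and $0\leq A''\leq1/R$. Then $0\leq A'\leq1$, so $k\equiv A'/(2A)$ satisfies $\int_\R k^2\leq1/(4R)$. Define
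\[
b(r)\equiv\frac12+B\int_r^\infty k^2,\qquad g\equiv dr^2+A(r)h,\qquad f\equiv\varphi+\int_0^r\big((n-1)k-b\big).
\]
The curvature and $|\nabla f|$ are bounded, and $\Delta_f=\partial_r^2+b\,\partial_r+A^{-1}\Delta_\varphi$. Note that
\[
A(k'+bk)\leq\frac{A''}2+\frac b2\leq\frac1{2R}+\frac14+\frac B{8R}\leq\frac12.
\]
For a $g$-unit vector $e$ tangent to $\Sigma$, the warped product formulas give
\begin{align*}
\Ric_f(\partial_r,\partial_r)&=-b'-(n-1)k^2=2\beta^2k^2,\\
|\Ric_f(\partial_r,e)|&=k\,|d\varphi(e)|\leq\beta kA^{-1/2},\\
\Ric_f(e,e)&\geq A^{-1}-k'-bk\geq(2A)^{-1}.
\end{align*}
Hence $\Ric_f\geq0$.

Suppose $\Delta_\varphi\psi=-\lambda\psi$. Then $\eta(r)\psi$ is $f$-harmonic if $\eta''+b\eta'=\lambda\eta/A$. For $r\leq0$ the coefficients are constant, and we take the solution that equals $e^{\mu r}$ there, with $\mu\geq0$. It is positive and nondecreasing on $\R$. The function $w\equiv\eta'/\eta\geq0$ solves $w'+w^2+bw=\lambda/A$, so $w'+\frac12w\leq\lambda/r$ for $r\geq2R$. Integration gives $\eta=O(r^{2\lambda})$ as $r\to\infty$. Thus $\eta\psi\in\cH_d(M)$ whenever $\lambda\leq d/2$. Since $\eta(0)=1$, independent eigenfunctions give independent harmonic functions.
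\end{proof}

Corollary \ref{c:spectrum} follows from this proposition and Theorem \ref{t:main}, applied in dimension $n+1$ with $d=2\lambda$.

\subsection{Closed manifolds with many small eigenvalues}

\begin{proposition}\label{p:closed}
There is an absolute constant $T_0\geq1$ such that, for all integers $m\geq1$ and all $T\geq T_0$, some closed connected $(\Sigma^{2m+2},h,\varphi)$ with $\Ric_\varphi\geq h$ has at least $e^{mT/2}$ eigenvalues in $[0,8mT^2]$.
\end{proposition}

\begin{proof}
(1) Let $\HH$ be the hyperbolic plane and let $\varrho$ be the distance from a fixed point. Given $y\in\HH$ with $\varrho(y)\leq T$, put $\chi\equiv(1-\dist(y,\cdot))_+$. With respect to $e^{-\varrho^2}d\vol$, the function $\chi e^{\varrho^2/2}$ has Rayleigh quotient
\[
\frac{\int|\nabla\chi+\chi\varrho\nabla\varrho|^2\,d\vol}{\int\chi^2\,d\vol}\leq\Big(\frac{\|\nabla\chi\|_2}{\|\chi\|_2}+T+1\Big)^2\leq4T^2
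\]
if $T_0$ is large. A maximal $2$-separated subset of $\{\varrho\leq T\}$ has at least $(\cosh T-1)/(\cosh2-1)\geq e^{T/2}$ points, again for large $T_0$.

Now let $\varrho$ denote the distance from the corresponding point of the $m$-fold product $\HH^m$. Taking products, we obtain at least $e^{mT/2}$ Lipschitz functions on $\HH^m$ whose supports have disjoint interiors, each with Rayleigh quotient at most $4mT^2$ for $e^{-\varrho^2}d\vol$. They vanish outside $\{\varrho\leq\ell/2\}$, where $\ell\equiv2\sqrt m(T+1)$.

(2) The Cartan-Hadamard manifold $\HH^m\times\R^3$ has $\Ric\geq-1$. Writing $z$ for the coordinate on $\R^3$, the function $\varphi\equiv\varrho^2+|z|^2$ has Hessian at least $2$. For $0<\epsilon\leq1/(2\ell^2)$ consider the closed convex hypersurface
\[
\Sigma\equiv\{\Theta=\ell^2\},\qquad\Theta\equiv\varrho^2+\epsilon^{-2}|z|^2,
\]
with induced metric $h$, outward unit normal $\mathbf n$, second fundamental form $\II=\nabla^2\Theta/|\nabla\Theta|\geq0$, and mean curvature $H=\tr\II$. On $\Sigma$ we have $|\nabla\varphi|\leq2\ell$ and $|\nabla\Theta|\leq2\ell/\epsilon$.

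Each tangent space of $\Sigma$ contains a $2$-plane in $\R^3$, on which $\II\geq1/(\epsilon\ell)\geq2\ell$. So at least two principal curvatures are at least $2\ell$, and every principal curvature $k_i$ satisfies $H-k_i\geq2\ell$. The ambient sectional curvatures are nonpositive, so the Gauss equation gives
\[
\Ric^\Sigma+\nabla^2_\Sigma\varphi\geq-h+2h+(H-\partial_{\mathbf n}\varphi)\,\II-\II^2\geq h.
\]

(3) The projection $\Sigma\to\HH^m$ is $1$-Lipschitz. Over $\{\varrho\leq\ell/2\}$ it pushes $e^{-\varphi}d\vol_h$ forward to
\[
4\pi\zeta^2\sqrt{1+|\nabla\zeta|^2}\,e^{-\zeta^2}\cdot e^{-\varrho^2}d\vol,\qquad\zeta\equiv\epsilon\sqrt{\ell^2-\varrho^2}.
\]
As $\epsilon\to0$, the ratio of the maximum to the minimum of the first factor on this set tends to $4/3$. For small $\epsilon$, pulling back the functions of step (1) therefore at most doubles their Rayleigh quotients. The min-max principle gives the claim.
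\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Suppose first that $d\geq16T_0^2n$. Put $m\equiv\lfloor(n-3)/2\rfloor\geq n/6$ and define $T\geq T_0$ by $d=16mT^2$. Propositions \ref{p:closed} and \ref{p:warp} give a manifold of dimension $2m+3$, which we multiply by $\R$ if $n$ is even. It satisfies
\[
\dim\cH_d(M)\geq e^{mT/2}=e^{\sqrt{md}/8}\geq e^{\sqrt{nd}/20}\geq\big(1+\sqrt{n/d}\,\big)^{d/20}.
\]

If $1\leq d<16T_0^2n$, take $M=\R^n$ and $f=0$. Put $k\equiv\min\{\lfloor d\rfloor,n\}\geq d/(16T_0^2)$, and choose $k$ disjoint blocks of $\lfloor n/k\rfloor$ coordinates. Any product of coordinates containing at most one factor from each block is harmonic of degree at most $d$. There are $(1+\lfloor n/k\rfloor)^k\geq(1+\sqrt{n/d})^{k/2}$ such products. In both cases the theorem holds with $c=1/(32T_0^2)$.
\end{proof}

\end{document}
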